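# Partition oracles for minor-free graphs with nearly optimal query complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a partition oracle for minor-free graphs of maximum degree $d$ that cuts at most $\varepsilon dn$ edges and makes $\tilde O(1/(d\varepsilon^2))$ queries per call, in the worst case. This is optimal up to logarithmic factors, in both $d$ and $\varepsilon$, already for planar graphs. The oracle runs in time $\varepsilon^{-4-o(1)}$ and uses $\operatorname{polylog}(1/\varepsilon)\cdot\log n$ random bits. The previous bounds were polynomials in $d/\varepsilon$ with exponents in the thousands. As a consequence, every minor-closed property is testable with $\tilde O(\varepsilon^{-3})$ queries.

## 1. Introduction

Let $G=(V,E)$ be a simple graph with $V=[n]$, $m$ edges and maximum degree at most $d$. A query $(v,j)$ returns the $j$th neighbor of $v$, or $\bot$ if $j>\deg(v)$.

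An *$\varepsilon$-partition oracle* for a class of graphs receives a vertex $v$ and a random seed, and outputs a set containing $v$. Different calls share only the seed. For graphs in the class, we require two properties.

* **Consistency.** For every seed, the outputs form a partition of $V$ into connected sets.
* **Cut bound.** With probability at least $2/3$, at most $\varepsilon dn$ edges join different sets.

Running time counts arithmetic operations and operations on $O(\log n)$-bit words.

### Previous results

Hassidim, Kelner, Nguyen and Onak [HKNO] introduced partition oracles. For minor-free graphs they gave one whose complexity is exponential in $\operatorname{poly}(d/\varepsilon)$. Levi and Ron [LR] improved this to $(d/\varepsilon)^{O(\log(1/\varepsilon))}$.

Kumar, Seshadhri and Stolman [KSS21] achieved $\operatorname{poly}(d/\varepsilon)$ queries and time. Their exponents, which they did not optimize, are very large: diffusions are truncated at $d^{-60}\varepsilon^{3000}$, and the stated time bound exceeds $\varepsilon^{-30000}$. Levi and Shoshan [LS] obtained polynomial bounds for a weaker "covering" oracle. Recently, Kumar, Lahiri and Seshadhri [KLS] implemented the oracle of [KSS21] with a seed of $\operatorname{poly}(d/\varepsilon)\log n$ bits. To our knowledge, these are the best previous bounds.

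### New results

**Theorem 1.** Fix a proper minor-closed class $\mathcal C$. Let $d\ge1$, $0<\varepsilon<1$ and $\nu=\lceil 1/(d\varepsilon^2)\rceil$. The graphs of maximum degree at most $d$ in $\mathcal C$ have an $\varepsilon$-partition oracle with

* $O(\nu\log^c(2\nu))$ queries per call,
* $O(\nu^{2+o(1)})$ time per call, and
* a seed of $O(\log^c(2\nu)\log n)$ bits.

Here $c$ is an absolute constant, and the implied constants depend only on $\mathcal C$. The expected number of cut edges is at most $\varepsilon dn/3$. Consistency and the resource bounds hold for every seed, even if $G\notin\mathcal C$.

**Theorem 2.** If $d\ge4$ and $\varepsilon d\le 1/10$, every $\varepsilon$-partition oracle for planar graphs of maximum degree $d$ makes $\Omega(1/(d\varepsilon^2))$ queries in the worst case.

When $\varepsilon d$ exceeds a large constant, the partition into singletons suffices. Thus the theorems determine the query complexity up to logarithmic factors. We do not determine the optimal running time.

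Theorem 1 follows from a result about arbitrary graphs. Write $\operatorname{vol}(S)=\sum_{v\in S}\deg(v)$. The *energy* of a map $F$ from $V$ to a Euclidean space is
$$\mathcal E(F)=\sum_{uv\in E}\|F(u)-F(v)\|^2 .$$
Call $F$ *$K$-spread* if $\operatorname{vol}\{x:\|F(x)-F(w)\|\le1\}\le K$ for every $w\in V$. Let $\Gamma_K(G)$ be the infimum of the energies of $K$-spread maps. For $K\ge d$, mapping the vertices to orthonormal vectors shows that $\Gamma_K(G)\le2m$.

**Theorem 3.** Let $K\ge\max(d,128)$ be a power of two, and let $\tilde O$ hide absolute powers of $\log K$. There is an oracle with a seed of $\tilde O(1)\cdot\log n$ bits that, on every graph of maximum degree at most $d$ and for every seed, is consistent, makes $\tilde O(K)$ queries and runs in time $K^{2+o(1)}$. The expected number of edges it cuts is
$$\tilde O\Big(\sqrt{m\,\Gamma_K(G)}+m/\sqrt K\Big).$$

### Method

As in [KSS21], clusters come from random walks in the whole graph, and each vertex joins the first cluster containing it. Three further ideas give the tight bound.

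1. We sample PageRank level sets so sparsely that a vertex typically lies in only polylogarithmically many. This is a form of correlated sampling [KT, Hol].
2. We use walks of all dyadic lengths up to $K$. A chaining argument shows that few vertices need short walks. It relies on the spreading weights of Kelner, Lee, Price and Teng [KLPT]. Such weights were used to control random walks by Lee [Lee21].
3. Finding the cluster of each vertex of a part separately would cost about $K^2$ queries. We avoid this by splitting the level sets into *cells* whose vertices have nearly the same walk distribution. One representative can then find every cell that competes for any vertex of its own cell.

We also use the push algorithm of [ACL], bit-sampling hashes as in [IM], and a variant of the entropy estimate for random walks (see [BDKY]).

## 2. Preliminaries

Sections 2–4 prove Theorem 3. Isolated vertices are returned as singletons, so assume there are none. A degree can be found by binary search with $O(\log K)$ queries.

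### Parameters

Let $J=\log_2K$. Let $N$ be the least power of two with $N\ge12(J+1)K$, so that $N=\tilde O(K)$ and $N\le K^3$. The sets of *rates* and *thresholds* are
$$\mathcal Q=\{1,\tfrac12,\tfrac14,\dots,\tfrac1K\},\qquad \mathcal T=\{1,\tfrac12,\tfrac14,\dots,\tfrac1N\}.$$
Put
$$\kappa=20J,\qquad \Lambda=192\kappa,\qquad H=\Lambda|\mathcal Q||\mathcal T|,\qquad T=800\kappa N .$$

Let $X$ be a sum of $\kappa$-wise independent indicators with mean $\mu$. For even $\kappa\ge4$, Bellare and Rompel [BR] prove that $\Pr[|X-\mu|\ge t]\le8((\kappa\mu+\kappa^2)/t^2)^{\kappa/2}$. Taking $t=\mu$ and $t=3H$ gives
$$\mu\ge8\kappa\ \Rightarrow\ \Pr[X=0]\le K^{-19},\qquad \mu\le3H\ \Rightarrow\ \Pr[X>6H]\le K^{-19}. \tag{1}$$

### Stopped random walks

Let $D$ be the degree matrix, $A$ the adjacency matrix, and $L=D-A$. For $R\subseteq V$ and $q\in\mathcal Q$, define
$$k_q^R=q\big((qD+L)_{R,R}\big)^{-1},\qquad P_q^R(w,x)=k_q^R(w,x)\deg(x).$$
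Both are extended by zero outside $R\times R$. We omit the superscript when $R=V$, and write $P^R_q(w,S)=\sum_{x\in S}P^R_q(w,x)$.

Consider a simple random walk from $w$ that stops, before each step, with probability $q/(1+q)$. Expanding the inverse as a geometric series shows that $P_q^R(w,x)$ is the probability that the walk stops at $x$ without having left $R$. In particular, $k_q^R$ is symmetric, $0\le k_q^R\le k_q\le1$ entrywise, and $P_q$ is stochastic with stationary measure $\deg$.

With $\Delta=D^{-1}L$ we have $P_q=q(qI+\Delta)^{-1}$. Therefore
$$P_{q/2}=P_q\cdot\tfrac12(I+P_{q/2}). \tag{2}$$
Multiplying a row vector by a stochastic matrix does not increase its $\ell_1$ norm. Hence, for rates $q'\le q$,
$$\|P_{q'}(u,\cdot)-P_{q'}(v,\cdot)\|_1\le\|P_q(u,\cdot)-P_q(v,\cdot)\|_1 . \tag{3}$$

**Lemma 4 (push algorithm [ACL]).** Let $\mu\ge0$ be a row vector with $\|\mu\|_1\le1$, let $q\in\mathcal Q$, and let $K^{-O(1)}\le\gamma<1$. A deterministic procedure $\mathrm{Push}(\mu,q,\gamma)$ finds a set $U$ with $\operatorname{vol}(U)\le1/\gamma$, its adjacency lists, and a vector $p\ge0$ supported on $U$, such that coordinatewise
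$$p\le\mu P_q^U\le\mu P_q\le p+2\gamma\deg .$$
It uses $\tilde O(|\operatorname{supp}\mu|+1/\gamma)$ queries and $\tilde O(|\operatorname{supp}\mu|+K/\gamma)$ time.

*Proof.* Let $\alpha=q/(1+q)$. Start with $p=0$ and $r=\mu$. While some $x$ has $r(x)\ge2\gamma\deg(x)$, *push* the least such $x$: subtract $\gamma\deg(x)$ from $r(x)$, add $\alpha\gamma\deg(x)$ to $p(x)$, and add $(1-\alpha)\gamma$ to $r(y)$ for each neighbor $y$. Let $U$ be the set of vertices ever pushed.

The total mass of $p+r$ is conserved. Each $x\in U$ retains $r(x)\ge\gamma\deg(x)$, so $\operatorname{vol}(U)\le1/\gamma$. We need only the adjacency lists of $U$ and the degrees of its neighbors and of $\operatorname{supp}\mu$. A push takes $\tilde O(\deg x)$ time and increases $\|p\|_1$ by $\alpha\gamma\deg(x)$. This gives the resource bounds.

For any $S\supseteq U$, conditioning on the first step of the walk shows that pushes preserve the identity $\mu P_q^S=p+rP_q^S$. Taking $S=U$ gives the first inequality. The second is monotonicity. Taking $S=V$ gives the third, because at termination $r\le2\gamma\deg$, and $\deg$ is stationary. ∎

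### Computing kernels

There is a deterministic algorithm that solves a Laplacian system with $M$ nonzero entries and polynomially bounded weights, to relative error $\xi$ in the energy norm, in time $M^{1+o(1)}\log(1/\xi)$ [CGL+, Corollary 6.9].

The matrix $(qD+L)_{R,R}$ is a weighted Laplacian with one row and column deleted, and its eigenvalues lie in $[1/K,3K]$. Suppose that $\operatorname{vol}(R)=\tilde O(K)$ and the adjacency lists of $R$ are known. Solving one system per column computes every entry of $k_q^R$ to error $K^{-10}$, in time $K^{2+o(1)}$ and with no further queries. We order rows by vertex name, so every call computes the same approximation.

## 3. The oracle

### 3.1 Regions

A *label* is a triple $i=(s,\rho,\tau)\in V\times\mathcal Q\times\mathcal T$. Write $\tau_i=\tau$, and put
$$k_i(x)=k_\rho(s,x),\qquad g_i(x)=\min\{1,k_i(x)/\tau\},\qquad \lambda_i=\tau\deg(s).$$
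Let $p$ be the vector returned by $\mathrm{Push}(e_s,\rho,\tau/2)$, where $e_s$ is the unit vector at $s$. The *region* of $i$ is $R_i=\{x:p(x)\ge\tau\deg(x)\}$. By Lemma 4,
$$\{k_i\ge2\tau\}\subseteq R_i\subseteq\{k_i\ge\tau\},\qquad \operatorname{vol}(R_i)\le1/\tau\le N. \tag{4}$$
In particular, $g_i=1$ on $R_i$.

Each label $i$ is *sampled* with probability $\pi_i=\min\{1,\Lambda\lambda_i\}$, and these choices are $\kappa$-wise independent. For every vertex $x$,
$$\sum_{i:\,x\in R_i}\pi_i\ \le\ \sum_i\pi_ig_i(x)\ \le\ \Lambda\sum_{\rho,\tau}\sum_s\deg(s)k_\rho(s,x)=H. \tag{5}$$

### 3.2 Lists

The *score* of label $i$ at vertex $v$ and rate $q$ is
$$S_{q,i}(v)=\sum_xP_q(v,x)g_i(x).$$

**Lemma 5.** Given $v$ and $q$, one can deterministically compute numbers $\hat S_{q,i}(v)$ with $|\hat S_{q,i}(v)-S_{q,i}(v)|\le0.01$ for all labels $i$ simultaneously. Only $\tilde O(K)$ of them are nonzero. The computation takes $\tilde O(K)$ queries and $K^{2+o(1)}$ time.

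*Proof.* Let $\gamma=1/(1000N)$, and let $\mu$ be the vector returned by $\mathrm{Push}(e_v,q,\gamma)$. For each rate $\rho$, let $U_\rho$ be the set returned by $\mathrm{Push}(\mu,\rho,\gamma)$. For $i=(s,\rho,\tau)$, put
$$S'_i=\sum_x\mu(x)\min\{1,k_\rho^{U_\rho}(x,s)/\tau\}.$$
This vanishes unless $s\in U_\rho$. Moreover,
$$0\le S_{q,i}(v)-S'_i\le\sum_x\big(P_q(v,x)-\mu(x)\big)\frac{k_i(x)}\tau+\frac{(\mu P_\rho-\mu P_\rho^{U_\rho})(s)}{\tau\deg(s)} .$$
By Lemma 4 and $\sum_x\deg(x)k_i(x)=1$, each of the two terms is at most $2\gamma/\tau\le0.002$. Let $\hat S_{q,i}(v)$ be $S'_i$ evaluated with the approximate kernel of Section 2. This adds error at most $NK^{-10}$. There are $\tilde O(K)$ sums to evaluate, each with $\tilde O(K)$ terms. ∎

For $\theta>0$, define the *list*
$$\mathcal L_q(v,\theta)=\{i:\ i\text{ is sampled and }\hat S_{q,i}(v)\ge\theta\}.$$

### 3.3 Cells

Fix a rate $q$ and a label $i$, and write $R=R_i$. For each $w\in R$, deterministically compute a vector $a_w\in[0,1]^R$ whose entries are multiples of $1/(2NK)$ and which satisfies
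$$\|a_w-P_q^R(w,\cdot)\|_1\le1/K\le0.01. \tag{6}$$
Order its coordinates by vertex name, and pad it with zeros to length $N$.

The seed specifies $T$ *tests* $(x_t,y_t)$, each uniform in $[N]\times\{\frac1{2NK},\frac2{2NK},\dots,1\}$. The tests are $\kappa$-wise independent, and independent of the sampling of labels. The same tests are used for all pairs $(q,i)$.

The *signature* of $w\in R$ is the bit string $(\mathbf 1[a_w(x_t)\ge y_t])_{t\le T}$. For $u,w\in R$,
$$\Pr[\text{test $t$ distinguishes $u$ from $w$}]=\|a_u-a_w\|_1/N. \tag{7}$$

Partition $R$ into classes of equal signature. The *representative* of a class $C$ is its least vertex $z$. Call $C$ a *$(q,i)$-cell*, or a cell of rate $q$, if $i$ is sampled and
$$\|a_z\|_1\ge0.95,\qquad \|a_w-a_z\|_1\le0.01\quad\text{for all }w\in C. \tag{8}$$
For given $(q,i)$, all $(q,i)$-cells can be computed with $\tilde O(K)$ queries and $K^{2+o(1)}$ time.

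Because (8) is checked explicitly, the next lemma holds for every seed.

**Lemma 6.** Let $w$ belong to a $(q,i)$-cell with representative $z$. Then:

(a) $P_q^{R_i}(w,R_i)\ge0.93$, and $i\in\mathcal L_q(w,0.9)$.

(b) For every rate $q'\le q$,
$$\mathcal L_{q'}(w,0.9)\subseteq\mathcal L_{q'}(z,0.7)\subseteq\mathcal L_{q'}(w,0.5).$$

*Proof.* The first claim of (a) follows from (6) and (8). Since $g_i=1$ on $R_i$, it gives $S_{q,i}(w)\ge0.93$, and hence the second claim.

By (a), $\|P_q(w,\cdot)-P_q^{R_i}(w,\cdot)\|_1\le0.07$, and the same holds for $z$. By (6) and (8), $\|P_q^{R_i}(w,\cdot)-P_q^{R_i}(z,\cdot)\|_1\le0.03$. The triangle inequality and (3) give
$$\|P_{q'}(w,\cdot)-P_{q'}(z,\cdot)\|_1\le0.17 .$$
Every $g_j$ takes values in $[0,1]$, so $|\hat S_{q',j}(w)-\hat S_{q',j}(z)|\le0.19$ for every label $j$. This proves (b). ∎

### 3.4 The partition and its local computation

Order the pairs $(q,i)$ by increasing $q$, and then lexicographically by $i$. This orders the cells. Cells with the same pair are disjoint, so their relative order is irrelevant.

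Assign each vertex to the first cell containing it, if there is one. Call a cell of rate $q$ with representative $z$ *crowded* if $|\mathcal L_{q'}(z,0.7)|>6H$ for some rate $q'\le q$.

**The partition.** For each uncrowded cell, take the connected components of the subgraph induced by the vertices assigned to it. Make every remaining vertex a singleton.

**The oracle, on input $v$.**

1. For each rate $q$ in increasing order, compute $\mathcal L_q(v,0.9)$. If it has more than $6H$ labels, return $\{v\}$. Otherwise compute the $(q,i)$-cells for all $i$ in the list. If one contains $v$, let $C$ be the first such cell and go to Step 2. If all rates are exhausted, return $\{v\}$.
2. Let $z$ be the representative of $C$. Compute $\mathcal L_{q'}(z,0.7)$ for all rates $q'\le q$. If one has more than $6H$ labels, return $\{v\}$.
3. Compute the $(q',j)$-cells for all $q'\le q$ and $j\in\mathcal L_{q'}(z,0.7)$. Delete from $C$ the vertices of those cells that precede $C$. Return the component of $v$ in what remains.

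**Lemma 7.** For every graph and every seed, the oracle returns the part containing $v$, within the resource bounds of Theorem 3.

*Proof.* If $v$ lies in no cell, the oracle correctly returns $\{v\}$. Otherwise let $C$ be the first cell containing $v$, and let $q$ be its rate. By Lemma 6(a), Step 1 finds $C$ unless it stops at a long list of some rate $q'\le q$. In that case $C$ is crowded by Lemma 6(b), so $\{v\}$ is correct. Step 2 tests exactly whether $C$ is crowded.

Suppose that an earlier $(q',j)$-cell meets $C$ at a vertex $w$. Applying Lemma 6(a) to that cell and Lemma 6(b) to $C$ gives
$$j\in\mathcal L_{q'}(w,0.9)\subseteq\mathcal L_{q'}(z,0.7).$$
So Step 3 finds exactly the set of vertices assigned to $C$. Their adjacency lists were read when $C$ was computed.

The oracle computes $O(J)$ lists, and the cells of $O(JH)=\tilde O(1)$ pairs $(q,i)$. This gives the query and time bounds.

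The probabilities $\pi_i$ are multiples of $1/N$, and the tests range over a set whose size is a power of two. Both random families can therefore be generated by independent random polynomials of degree less than $\kappa$ over a binary field of size $(nK)^{O(1)}$. This uses $O(\kappa\log(nK))$ bits. ∎

## 4. The cut bound

Fix a $K$-spread map $F$ with $\mathcal E(F)\le\Gamma_K(G)+m/K$. It is used only in the analysis. Put
$$W=\mathcal E(F)+m/K\le3m .$$
We show that the expected number of cut edges is $\tilde O(\sqrt{mW})$, which proves Theorem 3.

### 4.1 Few vertices need short walks

Say that label $i$ *holds $w$ at rate $q$* if $P_q^{R_i}(w,R_i)\ge0.98$. Call $w$ *$q$-good* if
$$\sum_{i\text{ holds }w\text{ at rate }q}\lambda_i\ge\frac1{24},$$
and *$q$-bad* otherwise. These notions do not depend on the seed.

**Lemma 8.** For each rate $q$, the $q$-bad vertices have total volume $\tilde O(W/q)$.

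*Proof.* We first construct a fractional cover of almost all vertices by level sets. We then bound how much of each level set fails to be held.

**Step 1: walks rarely move far under $F$.** The operator $\Delta$ is self-adjoint and positive semidefinite for the inner product $\langle f,g\rangle_D=f^\top Dg$. Hence $I-P_\rho=\Delta(\rho I+\Delta)^{-1}\preceq\Delta/\rho$. For $f:V\to\mathbb R$, it follows that
$$\sum_{s,x}\deg(s)P_\rho(s,x)(f(s)-f(x))^2=2\langle f,(I-P_\rho)f\rangle_D\le2\mathcal E(f)/\rho .$$

Call a pair $(s,x)$ *far* if $\|F(s)-F(x)\|>1/(J+1)$. For $0\le j\le J$, let $b_j(s)$ be the probability that $(s,x)$ is far when $x\sim P_{2^{-j}}(s,\cdot)$. Sum the last inequality over the coordinates of $F$ and apply Markov's inequality. This gives
$$\sum_s\deg(s)b_j(s)\le2(J+1)^2\,2^j\,\mathcal E(F).$$
In particular, the set $X_0=\{w:b_0(w)>1/4\}$ has volume $\tilde O(W)$.

Put $c_j(s)=b_{j+1}(s)/2$ for $j<J$, and $c_J(s)=1$. Then
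$$\sum_{j=0}^J2^{-j}\sum_s\deg(s)c_j(s)\le2J(J+1)^2\mathcal E(F)+\frac{2m}K=\tilde O(W). \tag{9}$$
For a label $i=(s,2^{-j},\tau)$, write $c(i)=c_j(s)\in[0,1]$.

**Step 2: a fractional cover.** We claim that every $w\notin X_0$ satisfies
$$\sum_{i:\ k_i(w)\ge3\tau_i}\lambda_ic(i)\ge\frac1{12}. \tag{10}$$

Draw $Y_0\sim P_1(w,\cdot)$. For $j<J$, obtain $Y_{j+1}$ from $Y_j$ by one step of the kernel $\frac12(I+P_{2^{-j-1}})$. By (2), $Y_j$ has distribution $P_{2^{-j}}(w,\cdot)$. Given $Y_j=s$, the pair $(Y_j,Y_{j+1})$ is far with probability $c_j(s)$.

With probability at least $3/4$, the pair $(w,Y_0)$ is not far. On this event, let $j$ be the first index for which $(Y_j,Y_{j+1})$ is far, or let $j=J$ if there is none. By the triangle inequality, $Y_j$ lies in $B=\{x:\|F(x)-F(w)\|\le1\}$. A union bound over $j$ gives
$$\frac34\le\sum_{j=0}^J\sum_{s\in B}\deg(s)\,k_{2^{-j}}(s,w)\,c_j(s).$$

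Since $\operatorname{vol}(B)\le K$, the terms with $k_{2^{-j}}(s,w)<3/N$ contribute at most $3(J+1)K/N\le1/4$. For each other term, choose $\tau\in\mathcal T$ with $3\tau\le k_{2^{-j}}(s,w)<6\tau$. The label $(s,2^{-j},\tau)$ contributes at least one sixth of that term to the left side of (10). These labels are distinct, so (10) follows.

**Step 3: escape from one region.** For $i=(s,\rho,\tau)$, let $X_i$ be the set of vertices $w$ with $k_i(w)\ge3\tau$ that $i$ does not hold at rate $q$. We claim that
$$\operatorname{vol}(X_i)\le\frac{50\rho}{q\tau}. \tag{11}$$

Let $f=\min\{1,(k_i/\tau-2)_+\}$. It equals $1$ on $X_i$, and by (4) it vanishes outside $R=R_i$. It is a nondecreasing $(1/\tau)$-Lipschitz function of $k_i$. Since $Lk_i=\rho e_s-\rho Dk_i\le\rho e_s$,
$$\mathcal E(f)\le\frac1\tau\sum_{xy\in E}(f(x)-f(y))(k_i(x)-k_i(y))=\frac{f^\top Lk_i}\tau\le\frac\rho\tau .$$

Let $M=(qD+L)_{R,R}$, and let $u(w)=P_q^R(w,R)$ for $w\in R$. Then $0<u\le1$ and $(Mu)(w)=q\deg(w)$. On every edge $wx$ inside $R$,
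$$2f(w)f(x)\le f(w)^2\frac{u(x)}{u(w)}+f(x)^2\frac{u(w)}{u(x)} .$$
Summing over these edges gives the discrete Picone inequality
$$f^\top Mf\ge\sum_{w\in R}f(w)^2\frac{(Mu)(w)}{u(w)} .$$
The left side equals $\mathcal E(f)+q\sum_w\deg(w)f(w)^2$. As $u<0.98$ on $X_i$, we obtain
$$\mathcal E(f)\ge q\sum_{w\in R}\deg(w)f(w)^2\Big(\frac1{u(w)}-1\Big)\ge\frac{q\operatorname{vol}(X_i)}{50}.$$
This proves (11).

**Step 4: conclusion.** If $w\notin X_0$ is $q$-bad, then (10) and $c(i)\le1$ give $\sum_{i:\,w\in X_i}\lambda_ic(i)\ge1/24$. Multiply by $\deg(w)$ and sum over such $w$. By (11) and (9), their total volume is at most
$$24\sum_i\lambda_ic(i)\operatorname{vol}(X_i)\le\frac{1200\,|\mathcal T|}q\sum_{j=0}^J2^{-j}\sum_s\deg(s)c_j(s)=\tilde O(W/q).$$
Adding $\operatorname{vol}(X_0)$ completes the proof. ∎

### 4.2 Long walks from adjacent vertices are similar

**Lemma 9.** If $\operatorname{vol}(R)\le N$, then
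$$\sum_{uv\in E}\|P_q^R(u,\cdot)-P_q^R(v,\cdot)\|_1^2\le3q\operatorname{vol}(R)\ln(1+N).$$

*Proof.* For $x\in R$, put $h_x=k_q^R(\cdot,x)$ and $\phi_x=\ln(1+Nh_x)$. The function $\phi_x$ vanishes outside $R$ and takes values in $[0,\ln(1+N)]$. On $R$ we have $Lh_x\le qe_x$. Hence $\phi_x^\top Lh_x\le q\ln(1+N)$.

For $a,b\ge0$, the mean value theorem gives
$$(a-b)\big(\ln(1+Na)-\ln(1+Nb)\big)\ge\frac{(a-b)^2}{a+b+1/N}.$$
Consequently,
$$\sum_{uv\in E}\frac{(h_x(u)-h_x(v))^2}{h_x(u)+h_x(v)+1/N}\le q\ln(1+N). \tag{12}$$

For every edge $uv$, we have $\sum_{x\in R}\deg(x)(h_x(u)+h_x(v)+1/N)\le3$. By Cauchy–Schwarz,
$$\Big(\sum_{x\in R}\deg(x)|h_x(u)-h_x(v)|\Big)^2\le3\sum_{x\in R}\deg(x)\frac{(h_x(u)-h_x(v))^2}{h_x(u)+h_x(v)+1/N}.$$
The left side is $\|P_q^R(u,\cdot)-P_q^R(v,\cdot)\|_1^2$. Sum over the edges and apply (12). ∎

### 4.3 Counting cut edges

Call a vertex $w$ *unlucky* if, for some rate $q$, either

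* $|\mathcal L_q(w,0.5)|>6H$, or
* $w$ is $q$-good but lies in no cell of rate $q$.

**Lemma 10.** Each vertex is unlucky with probability at most $1/K$.

*Proof.* Fix $w$ and $q$. By (5), $\sum_i\pi_iS_{q,i}(w)\le H$. The labels with $\hat S_{q,i}(w)\ge0.5$ form a set that does not depend on the seed, and each has score at least $0.49$. So $\mathbb E|\mathcal L_q(w,0.5)|\le3H$. By (1), the first event has probability at most $K^{-19}$.

Suppose $w$ is $q$-good. Either some label holding $w$ at rate $q$ has $\pi_i=1$, or the expected number of sampled labels that do so is at least $\Lambda/24=8\kappa$. By (1), one is sampled except with probability $K^{-19}$.

Condition on the sampling, and fix such a label $i$. By (7), any two vertices of $R_i$ with $\|a_u-a_v\|_1>0.01$ are distinguished by at least $8\kappa$ tests in expectation. By (1) and a union bound, all such pairs get different signatures, except with probability $N^2K^{-19}$. When they do, the class of $w$ satisfies (8), because $\|a_w\|_1\ge0.97$. So this class is a cell.

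The total failure probability is at most $|\mathcal Q|(2+N^2)K^{-19}\le1/K$. ∎

*Proof of Theorem 3.* By Lemma 7, only the cut bound remains.

Let $E_{1/K}=E$. For a rate $q>1/K$, let $E_q$ be the set of edges whose endpoints are both $(q/2)$-bad. By Lemma 8 and $m\le KW$,
$$|E_q|=\tilde O(W/q)\qquad\text{for every }q\in\mathcal Q. \tag{13}$$

In expectation, at most $2m/K$ edges have an unlucky endpoint. By Lemma 8, $\tilde O(W)$ edges have a $1$-bad endpoint. Both quantities are $\tilde O(\sqrt{mW})$.

Consider any other cut edge $e=uv$. Both endpoints lie in cells. By Lemma 6(b), neither lies in a crowded cell. Take a first cell that meets $e$, say a $(q,i)$-cell. It contains exactly one endpoint, since otherwise $u$ and $v$ would be in the same part. If $q>1/K$, neither endpoint lies in a cell of rate $q/2$, so both are $(q/2)$-bad. Thus $e\in E_q$ in all cases.

It therefore suffices to bound, for each $q$, the expected number of edges of $E_q$ that have exactly one endpoint in some cell of rate $q$. Fix $q$, and put
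$$\delta_i(e)=\|P_q^{R_i}(u,\cdot)-P_q^{R_i}(v,\cdot)\|_1 .$$
A $(q,i)$-cell can contain an endpoint of $e$ only if $e$ meets $R_i$. In that case, the probability that some $(q,i)$-cell contains exactly one endpoint is at most
$$\pi_i\cdot800\kappa\,\big(\delta_i(e)+2/K\big). \tag{14}$$
If both endpoints lie in $R_i$, this follows from (6), (7) and a union bound over the tests. If only one does and it can belong to a $(q,i)$-cell, then $\delta_i(e)\ge0.93$ by Lemma 6(a), so (14) exceeds $\pi_i$.

By (5), we have $\sum_{i:\,e\cap R_i\ne\emptyset}\pi_i\le2H$ for every edge $e$, and $\sum_i\pi_i\operatorname{vol}(R_i)\le2mH$. The first bound shows that the terms $2/K$ in (14) contribute $\tilde O(m/K)$ in total. For the other terms, Cauchy–Schwarz, Lemma 9 and (13) give
$$\begin{aligned}
\sum_{e\in E_q}\ \sum_{i:\,e\cap R_i\ne\emptyset}\pi_i\delta_i(e)
&\le\big(2H|E_q|\big)^{1/2}\Big(\sum_i\pi_i\sum_{e\in E}\delta_i(e)^2\Big)^{1/2}\\
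&\le\big(2H|E_q|\big)^{1/2}\big(6qmH\ln(1+N)\big)^{1/2}\\
&=\tilde O(\sqrt{mW}).
\end{aligned}$$
Multiplying by $800\kappa$ and summing over the $J+1$ rates proves the theorem. ∎

## 5. Minor-free graphs

For nonnegative vertex weights, the weight of a path is the sum of the weights of its vertices. The distance between two vertices is the least weight of a path joining them. We use the following theorem of Kelner, Lee, Price and Teng. It is their duality theorem combined with their congestion bound for subset flows [KLPT]; see also [Lee17, Section 5].

**Spreading weights theorem.** For every $h\ge3$ there are $c_h>0$ and $r_h$ with the following property. Let $G'$ be a connected $K_h$-minor-free graph on $n'$ vertices, and let $r$ be an integer with $r_h\le r\le n'$. Then $G'$ has vertex weights $\omega_0\ge0$ with $\sum_v\omega_0(v)^2=1$, under which every set of $r$ vertices has average pairwise distance at least $c_h\sqrt{r/n'}$.

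We also use the fact that $K_h$-minor-free graphs satisfy $m\le C_hn$ for a constant $C_h$ [Mad].

**Lemma 11.** Let $G$ be $K_h$-minor-free with maximum degree at most $d$, where $h\ge3$. If $K\ge\max(2d,2r_h,128)$ is a power of two, then
$$\Gamma_K(G)=O_h\big(dn\log^2K/K\big).$$

*Proof.* We map vertices to unit vectors, using orthogonal subspaces for different components. So we may assume that $G$ is connected. If $\operatorname{vol}(V)\le K$, a constant map works, so assume otherwise.

Form $G'$ by attaching $\deg(v)$ new leaves to each vertex $v$. This graph is $K_h$-minor-free, and its number of vertices is at least $K$ and at most $O_h(n)$. Apply the spreading weights theorem with $r=K/2$ and rescale. We get weights $\omega_0$ with $\sum\omega_0^2=O_h(n/K)$, under which every set of $K/2$ vertices has average distance greater than $4$.

For $v\in V$, let $\omega(v)$ be $\omega_0(v)$ plus the largest weight of a new leaf at $v$. Then $\sum\omega^2\le2\sum\omega_0^2$. Give each edge $uv$ of $G$ length $\omega(u)+\omega(v)$, and let $\operatorname{dist}$ be the resulting shortest-path pseudometric on $V$.

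If $x\ne w$, each new leaf at $x$ is joined to $w$ by a path of $\omega_0$-weight at most $\operatorname{dist}(w,x)$. So the new leaves at vertices $x\ne w$ with $\operatorname{dist}(w,x)\le2$ have pairwise distances at most $4$. There are thus fewer than $K/2$ of them, and
$$\operatorname{vol}\{x:\operatorname{dist}(w,x)\le2\}\le K/2+d\le K. \tag{15}$$

Define vectors in $\mathbb R^V$ by
$$f_v(x)=\big(K^{1-\operatorname{dist}(v,x)}-1\big)_+,\qquad F(v)=f_v/\|f_v\| .$$
If $\operatorname{dist}(w,x)>2$, then $f_w$ and $f_x$ have disjoint supports, so $\|F(w)-F(x)\|=\sqrt2$. By (15), $F$ is $K$-spread.

The function $\psi(t)=(K^{1-t}-1)_+$ is continuous and nonincreasing, and $|\psi'|\le(\psi+1)\ln K$ for $t\ne1$. Therefore
$$|f_u(x)-f_v(x)|\le\operatorname{dist}(u,v)\,\big(f_u(x)+f_v(x)+1\big)\ln K .$$
The left side is nonzero for at most $2K$ vertices $x$, and $\|f_u\|\ge K-1\ge\sqrt{2K}$. Hence
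$$\|f_u-f_v\|\le3\operatorname{dist}(u,v)\max(\|f_u\|,\|f_v\|)\ln K .$$
For nonzero vectors $a,b$ we have $\big\|\frac a{\|a\|}-\frac b{\|b\|}\big\|\le\frac{2\|a-b\|}{\max(\|a\|,\|b\|)}$. So $\|F(u)-F(v)\|\le6\operatorname{dist}(u,v)\ln K$, and
$$\mathcal E(F)\le36\ln^2K\sum_{uv\in E}(\omega(u)+\omega(v))^2\le72\,d\ln^2K\sum_v\omega(v)^2=O_h\big(dn\log^2K/K\big).\qquad∎$$

*Proof of Theorem 1.* Choose $h\ge3$ such that all graphs in $\mathcal C$ are $K_h$-minor-free. If $\varepsilon d\ge3C_h$, output singletons.

Otherwise $d\le9C_h^2\nu$. By Theorem 3 and Lemma 11, for any power of two $K\ge\max(2d,2r_h,128)$, the expected number of cut edges is
$$O_h\big(n\sqrt{d/K}\,\log^{c_0}K\big),$$
where $c_0$ is an absolute constant. Choose $K=\Theta_h(\nu\log^{2c_0}(2\nu))$ with a sufficiently large constant. This $K$ is admissible, and the expectation is at most $\varepsilon dn/3$. Markov's inequality gives the cut bound, and Theorem 3 gives the other claims. ∎

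## 6. The lower bound

*Proof of Theorem 2.* Put $\eta=\varepsilon d\le1/10$ and $t=\lfloor d/4\rfloor$. Take an $a\times a$ grid with $a\ge1/\eta$, and replace each edge by $t$ internally disjoint paths of length two. The result is planar, has maximum degree at most $d$, and has $n_0\le3ta^2$ vertices. Add $n_0$ isolated vertices, so that $n\le6ta^2$.

Fix a seed for which the oracle cuts at most $\eta n$ edges. Call a grid edge *broken* if at least half of its $t$ paths contain a cut edge. At most $12\eta a^2$ grid edges are broken. Delete them from the grid, and let $b$ be the size of the largest remaining component.

A set of $s$ points of $\mathbb Z^2$ has at least $4\sqrt s$ boundary edges. Summing over the components gives
$$4a^2/\sqrt b\le24\eta a^2+4a\le28\eta a^2 .$$
Thus $b\ge1/(49\eta^2)>2$. The largest component lies in a single part $P$ of the partition. It has at least $b-1$ unbroken edges, and each contributes more than $t/2$ middle vertices to $P$. Therefore $|P|=\Omega(d/\eta^2)=\Omega(1/(d\varepsilon^2))$.

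Suppose that the oracle makes $Q$ queries on an input $v\in P$, and that $2Q+1<|P|$. At most $2Q+1$ vertices occur in the input, queries and answers. Since $|P|\le n_0$, some $x\in P$ and some isolated vertex $y$ do not occur.

Exchange the names of $x$ and $y$. The graph remains planar, and the oracle receives the same answers, so it outputs the same set $P$. This set now contains both $v$ and the isolated vertex $x$, which violates consistency. Hence $Q\ge(|P|-1)/2$. ∎

## 7. Consequences

A property is *monotone* if it is closed under taking subgraphs, and *additive* if it is closed under disjoint union.

**Corollary 12.**

(a) Every monotone additive property contained in a proper minor-closed class is testable in the bounded-degree model with $O(1/\varepsilon)+\operatorname{polylog}(1/\varepsilon)/(d\varepsilon^3)$ queries. Every minor-closed property, additive or not, is testable with $\varepsilon^{-3}\operatorname{polylog}(1/\varepsilon)$ queries.

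(b) Let $f$ be a graph parameter that is additive over disjoint unions and changes by $O(1)$ when an edge is added or removed. On a proper minor-closed class, $f$ can be approximated to within $\eta n$, for $\eta\le 1/2$, with $d\eta^{-4}\operatorname{polylog}(d/\eta)$ queries.

(c) Let $0<\beta<1$. Every hereditary class whose $n$-vertex graphs have balanced separators of size $O(n^{1-\beta})$ has an $\varepsilon$-partition oracle making $d\varepsilon^{-2/\beta}\operatorname{polylog}(d/\varepsilon)$ queries.

Part (a) improves the $O(d\varepsilon^{-42})$-query tester of [KSS19] for minor-closed properties such as planarity. Part (b) covers maximum matching, minimum vertex cover, maximum independent set and minimum dominating set.

*Proof.* (a) Let $\mathcal P$ be monotone and additive. We may assume that it contains the one-vertex graph. Run Theorem 1 with parameter $\varepsilon/60$, and perform two checks.

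1. Sample $O(1/\varepsilon)$ pairs in $[n]\times[d]$. Reject if more than an $\varepsilon/4$ fraction of them are cut edges.
2. Sample $O(1/\varepsilon)$ vertices. Reject if the part of one of them induces a graph outside $\mathcal P$.

The oracle has already read the adjacency lists of any non-singleton part it returns, so the query bound holds.

If $G\in\mathcal P$, then with probability at least $0.9$ at most $\varepsilon dn/16$ edges are cut. Check 1 then passes with probability at least $0.9$ by a Chernoff bound, and Check 2 always passes.

Suppose $G$ is $\varepsilon$-far from $\mathcal P$. If more than $\varepsilon dn/4$ edges are cut, Check 1 rejects with probability at least $0.9$. Otherwise, deleting the cut edges and all edges inside parts outside $\mathcal P$ produces a member of $\mathcal P$. So those parts contain at least $\varepsilon n$ vertices, and Check 2 rejects with probability at least $0.9$.

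Now let $\mathcal P$ be any proper minor-closed class. If its graphs have bounded order, testing is trivial. So assume it contains all edgeless graphs. By the graph minor theorem [RS], it has a finite list of forbidden minors. Let $t$ bound the total number of connected components of the graphs on this list. Each part has at most $s=\varepsilon^{-2}\operatorname{polylog}(1/\varepsilon)$ vertices. If $n\le4t^2s/\varepsilon$, read the whole graph, rejecting as soon as more than $C_hn$ edges are seen. Otherwise, keep Check 1, and in Check 2 reject if the disjoint union of the distinct sampled parts is outside $\mathcal P$. This union is a subgraph of $G$, so members of $\mathcal P$ are accepted as before.

Suppose $G$ is $\varepsilon$-far and at most $\varepsilon dn/4$ edges are cut. Call a component $Z$ of a forbidden minor *frequent* if the parts having a $Z$-minor cover at least $\varepsilon n/(2t)$ vertices. The one-vertex graph is always frequent. Delete the cut edges, and all edges in parts that contain an infrequent $Z$ as a minor. This deletes at most $\varepsilon dn/2$ edges, so some forbidden minor survives, and all its components are frequent. Any $t$ parts cover at most $ts\le\varepsilon n/(4t)$ vertices. So each sample has probability at least $\varepsilon/(4t)$ of supplying a new part for the next component. With probability at least $0.9$, $O(t^2/\varepsilon)$ samples find all the components in distinct parts, and the tester rejects.

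(b) Apply Theorem 1 with $\varepsilon$ a small constant multiple of $\eta/d$. With probability at least $0.9$, the sum of $f(G[P])$ over the parts $P$ is within $\eta n/2$ of $f(G)$. This sum equals $n\,\mathbb E_v[f(G[P_v])/|P_v|]$, where $P_v$ is the part of a uniform vertex $v$. The ratio is $O(1)$ in absolute value, since $G[P_v]$ has $O(|P_v|)$ edges. By Hoeffding's inequality, $O(\eta^{-2})$ samples suffice.

(c) For any $t\ge1$, the standard recursive use of separators [LT] removes $O(n/t^\beta)$ vertices and leaves components with at most $t$ vertices. Make each removed vertex a piece of its own, and map the pieces to orthonormal vectors. This shows that $\Gamma_K(G)=O(dn/t^\beta)$ for $K\ge dt$. Theorem 3 with $K=\Theta(dt)$ then cuts $dn\,t^{-\beta/2}\operatorname{polylog}(dt)$ edges in expectation. Take $t=\varepsilon^{-2/\beta}\operatorname{polylog}(d/\varepsilon)$. ∎
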